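\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dd}{\,{\rm d}}

\title{On the motion of a slender filament\\ in a viscous incompressible fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a filament of thickness $\ep$ moving freely in a three-dimensional Navier--Stokes fluid. The filament is either a rigid fibre or an elastic chain of about $1/\ep$ small bodies. Along any family of finite energy weak solutions, the fluid approaches the unperturbed flow at the rate $|\log\ep|^{-1/2}$, and the centreline converges to the solution of \emph{resistive force theory}. For the chain, this is the classical fourth order equation of an inextensible elastic filament. The Reynolds number is arbitrary and the shape of the bodies plays no role. Convergence holds as long as the unperturbed flow is smooth and the limit curve meets neither itself nor the wall.
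\end{abstract}

\section{Introduction}

The motion of flagella and flexible fibres is commonly computed from resistive force theory. A filament of unit length and thickness $\ep$ is assumed to feel, per unit length, the drag
\begin{equation}\label{rft}
-\frac{1}{|\log\ep|}\,R(\tau)(V-U),\qquad R(\tau)=2\pi(2\mathbb I-\tau\otimes\tau).
\end{equation}
Here $\tau$ is its unit tangent, $V$ its velocity, and $U$ the velocity the fluid would have in its absence. The law goes back to Gray and Hancock \cite{GH}, Cox \cite{Cox}, and Batchelor \cite{Bat}. Balancing it against bending forces gives the basic equation of elastohydrodynamics, see Wiggins and Goldstein \cite{WG}. We ask whether this equation follows from the coupled motion of fluid and filament.

For the \emph{steady Stokes} system, Mori, Ohm, and Spirn \cite{MOS} justified slender body theory for a filament of given shape. Gonzalez \cite{Gon} treated a rigid filament of vanishing radius, and H\"ofer, Prange, and Sueur \cite{HPS} identified the limit dynamics of several rigid filaments. Hadr\'e and H\"ofer \cite{HH} homogenized a family of fixed slender bodies. For flexible filaments, Ohm \cite{Ohm} solved a free boundary problem of fixed radius locally in time. The analysis of Mori and Ohm \cite{MO}, Albritton and Ohm \cite{AO}, and Alouges et al.\ \cite{ALLM} takes the drag law as its starting point.

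For the \emph{Navier--Stokes} system, Lacave \cite{La} showed that a fixed obstacle shrinking to a curve disappears in the limit. Moving bodies shrinking to a point were shown to be negligible by Lacave and Takahashi \cite{LT}, by He and Iftimie \cite{HI}, and, in a nearly incompressible planar fluid, by Feireisl, Roy, and Zarnescu \cite{FRZ}. Clusters of small balls are considered by Bravin et al.\ \cite{BFRZ}.

We know of no derivation of the dynamics of a flexible filament from a model in which the fluid is resolved, nor of a derivation of \eqref{rft} for a freely moving rigid fibre in a fluid with inertia. This paper gives both.

\subsection{Problem formulation}

Let $\Omega\subset\R^3$ be a smooth bounded domain. Outside the filament, the fluid obeys
\begin{equation}\label{NS}
\Div u=0,\qquad \partial_tu+\Div(u\otimes u)+\nabla p=\Delta u+b,\qquad u|_{\partial\Omega}=0,
\end{equation}
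with a given force $b\in L^2((0,T)\times\Omega)$. We put
\[
\ep=\frac1N,\qquad \la=\frac1{|\log\ep|},\qquad s_i=i\ep .
\]
The filament carries material points $X_0(t),\dots,X_N(t)$. Its centreline $X_\ep(t,\cdot)$ is the polygon with $X_\ep(t,s_i)=X_i(t)$. We fix $0<r_0<r$. The solid contains the balls $B(X_i,r_0\ep)$ and is contained in
\[
\mathcal B(t)=\bigcup_{i=0}^N B(X_i(t),r\ep).
\]
We consider two cases.
\begin{itemize}
\item[{\bf (F)}] \emph{Flexible chain.} There are $N+1$ bodies, one in each of these balls, and $r<\frac12$.
\item[{\bf (R)}] \emph{Rigid fibre.} There is one rigid body, $r$ is arbitrary, and $X_i=h(t)+Q(t)\gamma(s_i)$ with $Q(t)\in SO(3)$. Here $\gamma$ is a fixed embedded $C^2$ curve parametrized by arc length.
\end{itemize}
With $\tau_i=(X_i-X_{i-1})/\ep$, the elastic energy is $\la E(X_\ep)$, where
\begin{equation}\label{E}
E(X_\ep)=\frac1{2\ep}\sum_{i=1}^{N-1}|\tau_{i+1}-\tau_i|^2+K_\ep\,\ep\sum_{i=1}^N\big(|\tau_i|^2-1\big)^2,\qquad K_\ep\to\infty .
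\end{equation}
The first sum resists bending and the second resists stretching. In case (R), $E$ is a constant of the motion, and we take $K_\ep=1/\ep$.

The filament may also be driven by a line force $g$ and by couples $c$, such as those exerted by the motors of a flagellum. We assume $g,c\in C^1([0,T]\times[0,1];\R^3)$, with $c=0$ at $s=0,1$. Their power in a virtual velocity $Y$ is $\la W[Y]$, where
\[
W[Y]=\int_0^1\big(g\cdot Y+(c\times\partial_sX_\ep)\cdot\partial_sY\big)\dd s .
\]
The factor $\la$ makes these forces comparable with the drag.

\subsection{Main results}

Following \cite{FRZ}, we extend the velocity $u_\ep$ and the density $\varrho_\ep$ to the solid, and retain only a few structural properties of weak solutions. Velocities are extended by zero outside $\Omega$. Let $\eta$ be a smooth radial probability density supported in $B(0,r_0)$, and let $\eta_\ep=\ep^{-3}\eta(\cdot/\ep)$.

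\begin{itemize}
\item[{\bf (H1)}] We have $u_\ep\in L^\infty(0,T;L^2)\cap L^2(0,T;W^{1,2}_0)$, $\Div u_\ep=0$, and $X_i\in W^{1,\infty}(0,T)$. The density, including its initial value, lies between two fixed positive constants and equals $1$ outside $\mathcal B(t)$.

\item[{\bf (H2)}] The points $X_i$ move with the material:
\[
X_i'(t)=(\eta_\ep*u_\ep)(t,X_i(t))\quad\text{for a.a. }t .
\]

\item[{\bf (H3)}] Suppose that on $[0,T']$ the closures of the balls forming $\mathcal B(t)$ lie in $\Omega$ and, in case (F), are disjoint. Call a Lipschitz solenoidal field $\varphi$ on $[0,T']\times\overline\Omega$ \emph{admissible} if it vanishes on $\partial\Omega$ and, at each time, is constant on each ball in case (F), or is a single rigid velocity field on $\mathcal B(t)$ in case (R). For every such $\varphi$ and a.a.\ $t<T'$,
\begin{align*}
\Big[\int_\Omega\varrho_\ep u_\ep\cdot\varphi\Big]_0^t={}&\int_0^t\!\!\int_\Omega\big(\varrho_\ep u_\ep\cdot(\partial_t\varphi+u_\ep\cdot\nabla\varphi)-\nabla u_\ep:\nabla\varphi+b\cdot\varphi\big)\\
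&+\la\int_0^t\big(W[Y]-E'(X_\ep)[Y]\big),
\end{align*}
where $Y$ is the polygon with vertices $\varphi(t,X_i(t))$.

\item[{\bf (H4)}] For a.a.\ $t$,
\[
\Big[\frac12\int_\Omega\varrho_\ep|u_\ep|^2+\la E(X_\ep)\Big]_0^t+\int_0^t\!\!\int_\Omega|\nabla u_\ep|^2\le\int_0^t\!\!\int_\Omega b\cdot u_\ep+\la\int_0^tW[\partial_tX_\ep].
\]
\end{itemize}
The values at $t=0$ are those of the initial data. Weak solutions for rigid bodies with the no-slip condition have these properties, see the Appendix.

To state the limit problem, let $U$ be the unperturbed flow. For a curve $X(t,s)$ with $|X_s|=1$, put
\begin{equation}\label{F}
F=g-(c\times X_s)_s-R(X_s)\big(X_t-U(t,X)\big).
\end{equation}
In case (F), we look for $X\in L^2(0,T;W^{4,2})\cap W^{1,2}(0,T;L^2)$ and a tension $\sigma\in L^2(0,T;W^{1,2}_0)$ such that
\begin{equation}\label{limF}
X_{ssss}-(\sigma X_s)_s=F,\qquad |X_s|=1,\qquad X_{ss}=X_{sss}=0\ \text{ at }s=0,1 .
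\end{equation}
In case (R), we look for $X\in W^{1,2}(0,T;L^2)$ such that
\begin{equation}\label{limR}
X(t,\cdot)\text{ is a rigid displacement of }\gamma,\qquad\int_0^1F\dd s=\int_0^1X\times F\dd s=0 .
\end{equation}
The distance from contact is measured by
\[
D(X)=\min\Big\{\min_s{\rm dist}\big(X(s),\R^3\setminus\Omega\big),\ \inf_{s\ne s'}\frac{|X(s)-X(s')|}{|s-s'|}\Big\},
\]
which is Lipschitz continuous on $W^{1,\infty}(0,1)$.

\begin{Theorem}\label{main}
Let $U\in C^2([0,T]\times\overline\Omega)$ solve \eqref{NS} in the whole of $\Omega$. Let $X$ solve \eqref{limF} in case {\rm(F)}, or \eqref{limR} in case {\rm(R)}, with $D(X(t))>0$ for $t\in[0,T]$. Let $(\varrho_\ep,u_\ep,X_\ep)$ satisfy {\rm(H1)--(H4)} and
\begin{equation}\label{data}
\|u_\ep(0)-U(0)\|_{L^2}^2\le C\la,\qquad E(X_\ep(0))\le C,\qquad X_\ep(0)\to X(0)\text{ uniformly}.
\end{equation}
Then, as $\ep\to0$,
\begin{gather}
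\sup_{t\in[0,T]}\|X_\ep(t)-X(t)\|_{W^{1,\infty}(0,1)}\to0,\label{c1}\\
\|u_\ep-U\|^2_{L^\infty(0,T;L^2)}+\|\nabla(u_\ep-U)\|^2_{L^2(0,T;L^2)}\le\frac{C'}{|\log\ep|}.\label{c2}
\end{gather}
Moreover, the force exerted on the fluid is the opposite of \eqref{rft} to leading order: for every solenoidal $\Psi\in C_c^\infty((0,T)\times\Omega)$,
\begin{equation}\label{c3}
|\log\ep|\;\mathcal L_\ep(\Psi)\to\int_0^T\!\!\int_0^1R(X_s)\big(X_t-U(t,X)\big)\cdot\Psi(t,X)\dd s\dd t,
\end{equation}
where
\[
\mathcal L_\ep(\Psi)=\int_0^T\!\!\int_\Omega\big(-u_\ep\cdot(\partial_t\Psi+u_\ep\cdot\nabla\Psi)+\nabla u_\ep:\nabla\Psi-b\cdot\Psi\big).
\]
\end{Theorem}

No smallness is required of $U$, of the loads, or of the initial bending. The solution $X$ is unique, and the proof also constructs it up to the first contact. By Lemma \ref{cap} below, the rate in \eqref{c2} is optimal unless $X_t=U(t,X)$. The theorem has two limitations: it gives no rate in \eqref{c1}, and the flexible filament is a chain of bodies, not a three-dimensional elastic continuum.

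The method comes from \cite{FRZ}, which builds on \cite{HI}. A test function is corrected around the \emph{actual}, unknown position of the body by cutting off its potential. Its time derivative is then estimated in $W^{-1,2}$, so that a poor bound on the velocity of the body suffices. The limit is finally identified by a uniqueness theorem. A curve in space, like a point in the plane, has a logarithmically small capacity, which is why this scheme is relevant here. There are two additional obstacles.
\begin{itemize}
\item The drag is of order $\la$, which is the size of the error made by a logarithmic cut-off. The test functions must therefore nearly solve the Stokes system. We build them from Stokeslets, in the spirit of the classical computation for a chain of beads \cite{DE} and of the correctors in \cite{DGR}.
\item The curve is rough. Its curvature and its velocity are only square integrable, and the energy gives no uniform bound on the tension.
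\end{itemize}
Section \ref{S2} constructs the test functions. They are used in the energy balance in Section \ref{S3} and in the momentum balance in Section \ref{S4}. Section \ref{S5} proves uniqueness for the limit problem and completes the proof.

\section{Preparing the limit, geometry, test functions}\label{S2}

In this section we drop the index $\ep$ and write
\[
\tau=\partial_sX,\qquad V=\partial_tX,\qquad v=u-U .
\]
The norms of $L^p(0,1)$ and $L^p(\Omega)$ are denoted by $|\cdot|_p$ and $\|\cdot\|_p$. We fix $M,d>0$ and work on a time interval $[0,T']$ on which
\begin{equation}\label{boot}
E(X)\le M,\qquad D(X)\ge d .
\end{equation}
The parameter $\ep$ is small, depending on $M$ and $d$. Constants hidden in $\lesssim$ and $O(\cdot)$ are independent of $\ep$ and $t$, but may depend on $M$, $d$, and the test data. Constants denoted by $C_0$ are \emph{also independent of $M$ and $d$}.

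\subsection{Estimates along the curve}

Let $\hat\tau$ be the continuous piecewise affine function equal to $\tau_1$ on $[0,\ep]$ and to $\tau_i$ at $s_i$. By \eqref{E},
\begin{equation}\label{tau}
|\partial_s\hat\tau|_2^2\le2M,\qquad|\tau-\hat\tau|_\infty\lesssim\ep^{1/2},\qquad|\tau(s)-\tau(s')|\lesssim(|s-s'|+\ep)^{1/2}.
\end{equation}
Since $\int_0^1(|\tau|^2-1)^2\le M/K_\ep$, it follows that $|\tau|\to1$ uniformly. Hence there is $\delta_0=\delta_0(M)>0$ such that $|X(s)-X(s')|\ge\frac12|s-s'|$ for $|s-s'|\le\delta_0$. For the other pairs, $|X(s)-X(s')|\ge d\delta_0$.

Consequently, the balls $B(X_i,r'\ep)$ are disjoint for any fixed $r'<\frac12$. For any fixed $L$, the balls $B(X_i,L\ep)$ lie in $\Omega$, and two of them can meet only if $|i-j|\lesssim1$. In particular, (H3) applies on $[0,T']$.

If $X(s_*)$ is a point of the curve nearest to $x$, then $2|x-X(s)|\ge|X(s)-X(s_*)|$. Thus, for all $x\in\R^3$,
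\begin{equation}\label{line}
\int_0^1\frac{\dd s}{|x-X(s)|+\ep}\le\frac{C_0}\la,\qquad\int_0^1\frac{\dd s}{(|x-X(s)|+\ep)^k}\lesssim\ep^{1-k}\quad(k\ge2).
\end{equation}
As $V$ is piecewise affine, we also have
\begin{equation}\label{Vi}
\ep\sum_i|X_i'|^2\le6|V|_2^2,\qquad\text{so that}\qquad|X_i'|\lesssim\ep^{-1/2}|V|_2 .
\end{equation}

\begin{Lemma}\label{cap}
For $\psi\in W^{1,2}_0(\Omega)$, set $\overline\psi(s)=(\eta_\ep*\psi)(X(s))$. Then
\begin{equation}\label{trace}
|\overline\psi|_2\le C_0\la^{-1/2}\|\nabla\psi\|_2 .
\end{equation}
Moreover, for a.a.\ $t$,
\begin{equation}\label{V}
|V-U(X)-\overline v|_2\lesssim\|\nabla v\|_2+\ep,\qquad|V|_2\le C_0\big(1+\la^{-1/2}\|\nabla v\|_2\big).
\end{equation}
\end{Lemma}

\begin{proof}
For $f\in L^2(0,1)$, put $\mu_f=\int_0^1f(s)\,\eta_\ep(\cdot-X(s))\dd s$. By \eqref{line} and Schur's test,
\[
\|\mu_f\|_{\dot H^{-1}(\R^3)}^2\le C_0\int_0^1\!\!\int_0^1\frac{|f(s)||f(s')|}{|X(s)-X(s')|+\ep}\dd s\dd s'\le\frac{C_0}\la|f|_2^2 .
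\]
Since $\int_0^1f\cdot\overline\psi=\int\mu_f\cdot\psi$, this proves \eqref{trace}.

For $|s-s_i|\le\ep$, (H2) gives
\[
|X_i'-U(X(s))-\overline v(s)|\lesssim\ep+\ep^{-1/2}\|\nabla v\|_{L^2(B(X_i,(r_0+2)\ep))}.
\]
The vector $V(s)$ is a convex combination of two such $X_i'$, and the balls have bounded overlap. This gives the first bound in \eqref{V}. The second follows from the first and \eqref{trace}.
\end{proof}

\subsection{Construction of the test functions}

We use virtual velocities that rotate each link without stretching it. Let $a(t)$ and $\omega(t,s)$ be smooth vector functions, with $\omega$ independent of $s$ in case (R). Write $\omega_i=\omega(t,s_i)$, and let $Y$ be the polygon with vertices
\begin{equation}\label{Y}
Y_i=a+\omega_i\times X_i-\sum_{j<i}(\omega_{j+1}-\omega_j)\times X_j .
\end{equation}
Then $Y_i-Y_{i-1}=\ep\,\omega_i\times\tau_i$. Thus the stretching energy makes no contribution to $E'(X)[Y]$, and
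\begin{equation}\label{dE}
E'(X)[Y]=\sum_{i=1}^{N-1}\frac{\omega_{i+1}-\omega_i}\ep\cdot\big(\tau_{i+1}\times(\tau_{i+1}-\tau_i)\big).
\end{equation}
In addition,
\[
|Y|_\infty+|\partial_sY|_\infty\lesssim1,\qquad|\partial_tY|_2\lesssim1+|V|_2 .
\]

The tangent has no useful time derivative, so we smooth it at the scale $\delta=\la^{2/3}$. With a standard mollifier $j_\delta$ supported in $(-\delta,\delta)$, put
\[
\widetilde X(s)=(j_\delta*X)\big(\delta+(1-2\delta)s\big),\qquad\widetilde\tau=\partial_s\widetilde X,\qquad\widetilde V=\partial_t\widetilde X .
\]
By \eqref{tau}, and since $\ep^{1/2}\ll\delta$,
\begin{equation}\label{moll}
\begin{gathered}
|\widetilde\tau-\tau|_2\lesssim\delta,\qquad|\widetilde\tau-\tau|_\infty\lesssim\delta^{1/2},\qquad|\partial_s\widetilde\tau|_2\lesssim1,\\
\partial_t\widetilde\tau=\partial_s\widetilde V,\qquad|\widetilde V|_\infty\lesssim\delta^{-1/2}|V|_2,\qquad|\partial_s\widetilde V|_2\lesssim\delta^{-1}|V|_2 .
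\end{gathered}
\end{equation}
Finally, let
\[
\Phi(x)=\frac1{8\pi}\Big(\frac{\mathbb I}{|x|}+\frac{x\otimes x}{|x|^3}\Big)=(\mathbb I\Delta-\nabla^2)\frac{|x|}{8\pi}
\]
be the Stokeslet. For a unit vector $\tau$ we have $R(\tau)=(2\Phi(\tau))^{-1}$. We use this formula to define $R$ on $\R^3\setminus\{0\}$.

\begin{Proposition}\label{test}
Let $\Psi\in C^2([0,T]\times\overline\Omega)$ be solenoidal and vanish on $\partial\Omega$. Let $Y$ be given by \eqref{Y}, and set
\[
f=R(\widetilde\tau)\big(Y-\Psi(X)\big).
\]
There is a Lipschitz solenoidal field $w$, compactly supported in $\Omega$ and vanishing at all times at which $a,\omega,\Psi$ vanish, such that
\begin{equation}\label{target}
\Psi+w=Y_i\ \text{ on }B(X_i,r\ep)\ \text{ in case {\rm(F)}},\qquad\Psi+w=a+\omega\times x\ \text{ on }\mathcal B\ \text{ in case {\rm(R)}}.
\end{equation}
It satisfies
\begin{equation}\label{w1}
\|w\|_2\lesssim\la,\qquad\|w\|_3\lesssim\la^{2/3},\qquad\|\partial_tw\|_{W^{-1,2}}\lesssim\la^{2/3}(1+|V|_2),
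\end{equation}
and, for every solenoidal $\psi\in W^{1,2}_0(\Omega)$,
\begin{equation}\label{w2}
\Big|\int_\Omega\nabla w:\nabla\psi-\la\int_0^1f\cdot\overline\psi\dd s\Big|\lesssim\la^{2/3}\|\nabla\psi\|_2 .
\end{equation}
\end{Proposition}

\begin{proof}
We construct $w=w_0+y$, where $w_0$ is a superposition of Stokeslets and $y$ is a correction supported within distance $O(\ep)$ of the curve. Note that $f$ is bounded in $W^{1,2}(0,1)$, hence in $C^{1/2}$.

\medskip\noindent\textbf{Step 1: Stokeslets.}
Let $\xi\in C_c^\infty(B(0,d/2))$ be radial and equal to $1$ near the origin. Define
\[
\Phi_\ep=\eta_\ep*(\mathbb I\Delta-\nabla^2)\frac{\xi|x|}{8\pi},\qquad w_0(x)=\la\int_0^1\Phi_\ep(x-X(s))f(s)\dd s .
\]
The field $w_0$ is smooth in $x$, solenoidal, and compactly supported in $\Omega$. We have $\|\Phi_\ep\|_{L^2(\R^3)}\lesssim1$ and $|\nabla^k\Phi_\ep(x)|\lesssim(|x|+\ep)^{-1-k}$. Hence, by \eqref{line},
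\begin{equation}\label{w0}
\|w_0\|_2\lesssim\la,\qquad\|w_0\|_\infty\lesssim1,\qquad\|\nabla^kw_0\|_\infty\lesssim\la\ep^{-k}\quad(k=1,2).
\end{equation}
The distribution $-\Delta^2(\xi|x|/8\pi)$ is the sum of the Dirac mass and a function $\vartheta\in C_c^\infty$. Therefore $-\Delta w_0=\la(\mu_f+\vartheta*\mu_f)$ up to a gradient. Since $\|\vartheta*\mu_f\|_2\lesssim1$, the field $w_0$ satisfies \eqref{w2}, even with $\la$ in place of $\la^{2/3}$.

\medskip\noindent\textbf{Step 2: Time derivative of $w_0$.}
For $\psi\in W^{1,2}_0(\Omega)$, the function $\psi^*=\Phi_\ep*\psi$ satisfies $\|\psi^*\|_{W^{1,\infty}}\lesssim\|\nabla\psi\|_2$. Moreover,
\[
\int_\Omega\partial_tw_0\cdot\psi=\la\int_0^1\big(\partial_tf\cdot\psi^*(X)+f\cdot(V\cdot\nabla)\psi^*(X)\big)\dd s .
\]
All terms are $O(\la(1+|V|_2)\|\nabla\psi\|_2)$, except the one in which $\partial_t$ falls on $\widetilde\tau$. That term has the form $\la\int_0^1H\cdot\partial_s\widetilde V\dd s$, with $\|H\|_{W^{1,1}(0,1)}\lesssim\|\nabla\psi\|_2$. Integrating by parts and using \eqref{moll}, we bound it by $C\la\delta^{-1/2}|V|_2\|\nabla\psi\|_2$. Thus
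\begin{equation}\label{dtw0}
\|\partial_tw_0\|_{W^{-1,2}}\lesssim\la^{2/3}(1+|V|_2).
\end{equation}
We also have $|\partial_tf|_2\lesssim\delta^{-1}(1+|V|_2)$. The Cauchy--Schwarz inequality and \eqref{line} then give the crude bound
\begin{equation}\label{crude}
\|\partial_tw_0\|_\infty\lesssim\ep^{-3/2}(1+|V|_2).
\end{equation}

\medskip\noindent\textbf{Step 3: Values on the curve.}
Put $L_0=2r_0/d$. In the integral over $s'$ defining $w_0(X(s))$, the range $|s-s'|\le L_0\ep$ contributes $O(\la)$. In the remaining range we may replace $\Phi_\ep$ by $\Phi$ at a cost $O(\la)$, because
\[
|\Phi_\ep(x)-\Phi(x)|\lesssim\ep|x|^{-2}+1\qquad\text{for }|x|\ge2r_0\ep .
\]
The difference quotient $(X(s)-X(s'))/(s-s')$ has length at least $d$, and by \eqref{tau} it differs from $\tau(s)$ by $O(|s-s'|^{1/2})$. As $\Phi$ is even and homogeneous of degree $-1$,
\[
\Phi\big(X(s)-X(s')\big)f(s')=\frac{\Phi(\tau(s))f(s)}{|s-s'|}+O(|s-s'|^{-1/2}).
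\]
Integration in $s'$ yields
\[
w_0(X(s))=2\Phi(\tau(s))f(s)+O\big(\la+\la|\log(s(1-s))|\big).
\]
By the definition of $f$ and \eqref{moll},
\begin{equation}\label{mis}
|Y-\Psi(X)-w_0(X)|_2\lesssim\delta+\la\lesssim\la^{2/3}.
\end{equation}

\medskip\noindent\textbf{Step 4: Local potentials.}
The discrepancy still to be removed is the solenoidal field
\[
z_i=Y_i-\Psi-w_0\ \text{ in case (F)},\qquad z_i=a+\omega\times x-\Psi-w_0\ \text{ in case (R)}.
\]
Put $e_i=\la+|z_i(X_i)|$. On $B(X_i,L\ep)$, for any fixed $L$, \eqref{w0} and \eqref{crude} give
\[
|z_i|\lesssim e_i\lesssim1,\qquad\ep|\nabla z_i|+\ep^2|\nabla^2z_i|\lesssim\la,\qquad|\partial_tz_i|\lesssim\ep^{-3/2}(1+|V|_2).
\]
The function in \eqref{mis} varies by $O(\la)$ on intervals of length $\ep$. Hence $e_j\lesssim e_i$ for $|i-j|\lesssim1$, and
\begin{equation}\label{ei}
\ep\sum_ie_i^2\lesssim\la^{4/3}.
\end{equation}
Poincar\'e's formula
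\begin{equation}\label{Poin}
A_i(x)=\Big(\int_0^1\ell\,z_i\big(X_i+\ell(x-X_i)\big)\dd\ell\Big)\times(x-X_i)
\end{equation}
defines a potential, $\curl A_i=z_i$. By \eqref{Vi}, it satisfies on $B(X_i,L\ep)$
\begin{equation}\label{A}
|\nabla^kA_i|\lesssim\ep^{1-k}e_i\quad(k=0,1,2),\qquad|\partial_tA_i|\lesssim\ep^{-1/2}(1+|V|_2).
\end{equation}

We need a single potential $A$ on $\mathcal O=\bigcup_iB(X_i,r'\ep)$, where $r'>r$ is fixed. In case (F), take $r'<\frac12$. The balls are then disjoint, and we set $A=A_i$ on each of them.

In case (R), $z_i=z$ is independent of $i$, and we glue the $A_i$ together. Fix a nonnegative $\kappa\in C_c^\infty(\R^3)$ that is positive on $\overline{B(0,r')}$, and define on $\mathcal O$
\[
\theta_i(x)=\frac{\kappa((x-X_i)/\ep)}{\sum_j\kappa((x-X_j)/\ep)},\qquad\Theta_i=\sum_{j>i}\theta_j .
\]
The gradient $\nabla\Theta_i$ vanishes unless bumps with indices on both sides of $i$ overlap. It is therefore supported within distance $O(\ep)$ of $X_i$. There $A_{i+1}-A_i$ is curl-free, so it is the gradient of
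\[
G_i(x)=\int_0^1(A_{i+1}-A_i)\big(X_i+\ell(x-X_i)\big)\cdot(x-X_i)\dd\ell .
\]
We set
\[
A=\sum_{i=0}^N\theta_iA_i+\sum_{i=0}^{N-1}G_i\nabla\Theta_i .
\]
Summation by parts gives $\sum\nabla\theta_i\times A_i=\sum\nabla\Theta_i\times\nabla G_i$, and this cancels the curl of the second sum. Thus $\curl A=z$ in $\mathcal O$. Each space derivative of $\theta_i$ or $\Theta_i$ costs a factor $\ep^{-1}$, and a time derivative costs $\ep^{-3/2}|V|_2$. Hence $A$ obeys \eqref{A} on $B(X_i,r'\ep)$.

\medskip\noindent\textbf{Step 5: Cutting off the potential.}
Let $\chi\in C_c^\infty(B(0,r'))$ equal $1$ on $B(0,r)$, and put
\[
\Xi=1-\prod_i\Big(1-\chi\Big(\frac{x-X_i}\ep\Big)\Big),\qquad y=\curl(\Xi A),\qquad w=w_0+y .
\]
Then \eqref{target} holds. On $B(X_i,r'\ep)$ we have $|y|+\ep|\nabla y|\lesssim e_i$. Since $|\mathcal O|\lesssim\ep^2$, \eqref{ei} and \eqref{A} give
\begin{gather*}
\|y\|_\infty\lesssim1,\qquad\|y\|_2\lesssim\ep,\qquad\|\nabla y\|_2\lesssim\la^{2/3},\\
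\|\partial_ty\|_{W^{-1,2}}\lesssim\|\partial_t(\Xi A)\|_2\lesssim\ep^{1/2}(1+|V|_2).
\end{gather*}
Together with Steps 1 and 2, this proves \eqref{w1} and \eqref{w2}. The $L^3$ bound follows by interpolation between $L^2$ and $L^\infty$. For fixed $\ep$, the field $w$ is Lipschitz because the $X_i$ are Lipschitz and $\Psi\in C^2$.
\end{proof}

\section{Passing to the limit, the energy balance}\label{S3}

We apply Proposition \ref{test} with $\Psi=U$ and $a=\omega=0$. The field $\varphi=U+w$ is admissible and vanishes on $\mathcal B(t)$, so it sees neither the elastic forces nor the density of the solid. Here $|f|_2\le C_0$. Taking $\psi=w$ in \eqref{w2} and using \eqref{trace}, we obtain
\begin{equation}\label{gradw}
\|\nabla w\|_2\le C_0\la^{1/2}.
\end{equation}
Introduce the relative energy
\[
\mathcal E=\frac12\int_\Omega\varrho|q|^2+\la E(X),\qquad q=u-\varphi=v-w .
\]
We subtract (H3) from (H4), add the identity for $\frac12\|\varphi\|_2^2$, and express $\int b\cdot q$ through the equation for $U$. For a.a.\ $t<T'$, this gives
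\begin{equation}\label{rel}
[\mathcal E]_0^t\le\int_0^t\!\!\int_\Omega\Big(-\nabla v:\nabla q-\partial_tw\cdot q-(v\cdot\nabla U)\cdot q+(u\cdot\nabla q)\cdot w\Big)+\la\int_0^tW[V].
\end{equation}
By \eqref{V} and \eqref{gradw}, $|V|_2\le C_0(1+\la^{-1/2}\|\nabla q\|_2)$. Using also \eqref{w1} and the embedding $W^{1,2}_0\subset L^6$, we find
\begin{align*}
-\int\nabla v:\nabla q&\le-\|\nabla q\|_2^2+C_0\la^{1/2}\|\nabla q\|_2,\\
\Big|\int\partial_tw\cdot q\Big|&\lesssim\la^{2/3}\|\nabla q\|_2+\la^{1/6}\|\nabla q\|_2^2,\\
\Big|\int(v\cdot\nabla U)\cdot q\Big|&\le C_0(\mathcal E+\la),\\
\Big|\int(u\cdot\nabla q)\cdot w\Big|&\lesssim\big(\|w\|_2+\|v\|_6\|w\|_3\big)\|\nabla q\|_2\lesssim\la^{2/3}(1+\|\nabla q\|_2)\|\nabla q\|_2 .
\end{align*}
Since $c$ vanishes at the ends, summation by parts and \eqref{Vi} give $|W[V]|\le C_0(1+E(X)^{1/2})|V|_2$. Hence
\[
\la|W[V]|\le C_0(\la+\mathcal E)^{1/2}\big(\la^{1/2}+\|\nabla q\|_2\big).
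\]
Every constant that depends on $M$ or $d$ comes with a spare power of $\la$. For small $\ep$, we therefore have
\[
\mathcal E(t)+\frac12\int_0^t\|\nabla q\|_2^2\le\mathcal E(0)+C_0\int_0^t(\mathcal E+\la),
\]
and $\mathcal E(0)\le C_0\la$ by \eqref{data}. Gronwall's lemma yields
\begin{equation}\label{apriori}
\operatorname*{ess\,sup}_{(0,T')}\|v\|_2^2+\int_0^{T'}\|\nabla v\|_2^2\le C_0\la,\qquad\sup_{[0,T']}E(X)+\int_0^{T'}|V|_2^2\le C_0 .
\end{equation}

We now restore the index $\ep$. Fix $M$ larger than the constants in \eqref{data} and \eqref{apriori}, and fix $0<d<D(X(0))$. By \eqref{data} and \eqref{tau}, $X_\ep(0)\to X(0)$ in $W^{1,\infty}$. Let $T_\ep\le T$ be the largest time such that \eqref{boot} holds on $[0,T_\ep]$. By \eqref{apriori}, the energy cannot reach $M$, so
\begin{equation}\label{alt}
T_\ep=T\qquad\text{or}\qquad D(X_\ep(T_\ep))=d .
\end{equation}

The stopped curves $X_\ep(\min\{t,T_\ep\})$ are bounded in $W^{1,2}(0,T;L^2)$. By \eqref{tau}, they lie within $O(\ep^{1/2})$, in $W^{1,\infty}(0,1)$, of a bounded subset of $W^{2,2}(0,1)$. Interpolation and the Arzel\`a--Ascoli theorem give a subsequence along which $T_\ep\to T_*$ and the stopped curves satisfy
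\begin{equation}\label{conv}
X_\ep\to X^*\ \text{ in }C([0,T];W^{1,\infty}),\qquad\partial_tX_\ep\rightharpoonup X^*_t,\quad\partial_s\hat\tau_\ep\rightharpoonup X^*_{ss}\ \text{ in }L^2((0,T)\times(0,1)).
\end{equation}
The limit belongs to $L^\infty(0,T;W^{2,2})\cap W^{1,2}(0,T;L^2)$ and satisfies $|X^*_s|=1$. In case (R), $X^*(t)$ is a rigid displacement of $\gamma$ for each $t$.

\section{Passing to the limit, the momentum balance}\label{S4}

Let $a,\omega,\Psi$ be as in Proposition \ref{test}, with compact support in $t\in(0,T_*)$. For small $\ep$, the corresponding field $w$ is compactly supported in $t\in(0,T_\ep)$, and we extend it by zero. Subtracting the equation for $U$, tested with $w$, gives
\[
\mathcal L_\ep(w)=\int_0^T\!\!\int_\Omega\Big(\nabla v:\nabla w-v\cdot\partial_tw+(U\cdot\nabla v+v\cdot\nabla U+v\cdot\nabla v)\cdot w\Big).
\]
We estimate the terms using \eqref{apriori}.

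\medskip\noindent\textbf{Step 1: Viscosity.}
By \eqref{w2} and \eqref{V},
\[
\int_0^T\!\!\int_\Omega\nabla v:\nabla w=\la\int_0^T\!\!\int_0^1f\cdot\big(\partial_tX_\ep-U(X_\ep)\big)+O(\la^{7/6}).
\]

\medskip\noindent\textbf{Step 2: Inertia of the fluid.}
By \eqref{w1}, the term containing $\partial_tw$ is $O(\la^{2/3}\la^{1/2})$. The two terms containing $U$ are $O(\la^{3/2})$. The quadratic term is bounded by
\[
\int_0^T\|v\|_6\|\nabla v\|_2\|w\|_3\lesssim\la^{5/3}.
\]
In view of \eqref{moll} and \eqref{conv}, the functions $\widetilde\tau$, $Y$, and $f$ converge uniformly. We conclude that
\begin{equation}\label{Lw}
\frac{\mathcal L_\ep(w)}\la\to\int_0^{T_*}\!\!\int_0^1R(X^*_s)\big(X^*_t-U(X^*)\big)\cdot\big(Y^*-\Psi(X^*)\big),
\end{equation}
where
\[
Y^*=a+\omega\times X^*-\int_0^s\omega_s\times X^*,\qquad Y^*_s=\omega\times X^*_s .
\]

\medskip\noindent\textbf{Step 3: Inertia of the solid.}
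By \eqref{target}, the field $\varphi=\Psi+w$ is admissible. On $\mathcal B(t)$, a set of measure $O(\ep^2)$, it satisfies $|\nabla\varphi|\lesssim1$ and $|\partial_t\varphi|\lesssim\ep^{-1/2}(1+|\partial_tX_\ep|_2)$. Therefore
\[
\Big|\int_\Omega(\varrho_\ep-1)u_\ep\cdot(\partial_t\varphi+u_\ep\cdot\nabla\varphi)\Big|\lesssim\ep^{1/2}(1+|\partial_tX_\ep|_2)\|u_\ep\|_2+\ep^{4/3}\|u_\ep\|_6^2,
\]
and (H3) becomes
\begin{equation}\label{bal}
\mathcal L_\ep(\Psi)+\mathcal L_\ep(w)=\la\int_0^T\big(W[Y]-E'(X_\ep)[Y]\big)+O(\ep^{1/2}).
\end{equation}

\medskip\noindent\textbf{Step 4: The two choices of test data.}
If $a=\omega=0$, then $Y=0$, and \eqref{Lw} and \eqref{bal} give \eqref{c3}, with $X^*$ and $T_*$ in place of $X$ and $T$.

Now take $\Psi=0$. Expression \eqref{dE} is a product of the weakly convergent factor $\partial_s\hat\tau_\ep$ and uniformly convergent factors. We may thus pass to the limit in \eqref{bal} after dividing by $\la$. Localizing in time, we find that $X^*$ satisfies, for a.a.\ $t\in(0,T_*)$,
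\begin{equation}\label{weak}
\int_0^1F\cdot\Big(a+\int_0^s\omega\times X_s\Big)\dd s=\int_0^1\omega_s\cdot(X_s\times X_{ss})\dd s,
\end{equation}
with $F$ as in \eqref{F}. This holds for all $a\in\R^3$, and for all $\omega\in W^{1,2}(0,1)$ in case (F) or all constant $\omega$ in case (R).

\section{Proof of Theorem \ref{main}}\label{S5}

Solutions of \eqref{limF} or \eqref{limR} belong to $C([0,T];W^{2,2})$, and they satisfy \eqref{weak} by integration by parts. We prove the converse, together with uniqueness.

\begin{Lemma}\label{uniq}
Let $X\in L^\infty(0,T';W^{2,2})\cap W^{1,2}(0,T';L^2)$ take values in $\Omega$ and satisfy $|X_s|=1$ and \eqref{weak}. In case {\rm(R)}, suppose that each $X(t)$ is a rigid displacement of $\gamma$. Then $X$ solves \eqref{limF}, respectively \eqref{limR}, and is uniquely determined by $X(0)$.
\end{Lemma}

\begin{proof}
In case (R), the rigid displacements of $\gamma$ form a finite-dimensional manifold with tangent spaces $\{a+\omega\times X\}$. Since $R(X_s)\ge2\pi\mathbb I$, identity \eqref{weak} is an ordinary differential equation on this manifold with a Lipschitz right-hand side. It is equivalent to \eqref{limR}.

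Consider case (F). Write $\tau=X_s$, and denote the norm of $W^{1,2}(0,1)$ by $|\cdot|_{1,2}$. This space is an algebra.

\medskip\noindent\textbf{Step 1: Regularity.}
Put $\beta=1+|X_t|_2\in L^2(0,T')$, so that $|F|_2\lesssim\beta$. Define
\[
n(s)=\int_s^1F,\qquad m=\tau\times\tau_s .
\]
Choosing $\omega=0$ in \eqref{weak} gives $n\in W^{1,2}_0$. The identity then reads $\int\omega\cdot(\tau\times n)=\int\omega_s\cdot m$, whence
\begin{equation}\label{m}
m\in W^{1,2}_0,\qquad m_s=-\tau\times n .
\end{equation}
Thus $|m|_2\lesssim1$ and $|m_{ss}|_2\lesssim\beta$, so $|m|_{1,2}\lesssim\beta^{1/2}$. Differentiating $\tau_s=m\times\tau$, we obtain
\[
\tau_{ss}=\sigma\tau-n,\qquad\sigma=n\cdot\tau-|m|^2\in W^{1,2}_0,\qquad|\sigma|_{1,2}\lesssim\beta .
\]
Since $n_s=-F$, this is \eqref{limF}, including the boundary conditions and the stated regularity.

\medskip\noindent\textbf{Step 2: The constraint.}
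For a.a.\ $t$ and all $k\in W^{1,2}_0(0,1)$,
\begin{equation}\label{constr}
\int_0^1(k\tau)_s\cdot X_t\dd s=0 .
\end{equation}
Indeed, $(\tau(t')+\tau(t))\cdot(X(t')-X(t))_s=0$. Multiply by $k/(t'-t)$, integrate by parts, and let $t'\to t$. The tangent is weakly continuous in $W^{1,2}$, and the difference quotients of $X$ converge strongly in $L^2$ for a.a.\ $t$.

\medskip\noindent\textbf{Step 3: Uniqueness.}
Let $X^1,X^2$ be two solutions, and put
\[
Z=X^1-X^2,\qquad\beta=\beta^1+\beta^2,\qquad\zeta=\|Z\|_{W^{2,2}},\qquad\Lambda=|Z_t|_2+\beta\zeta .
\]
By \eqref{F},
\[
F^1-F^2=-R(\tau^1)Z_t+O(\beta\zeta)\quad\text{in }L^2(0,1),
\]
so $|n^1-n^2|_{1,2}\lesssim\Lambda$. Next, $|m^1-m^2|_2\lesssim\zeta$, and \eqref{m} gives $|(m^1-m^2)_{ss}|_2\lesssim\Lambda$. Hence $|m^1-m^2|_{1,2}\lesssim(\zeta\Lambda)^{1/2}$. It follows that $k=\sigma^1-\sigma^2$ satisfies
\[
|k|_{1,2}\lesssim\Lambda+\beta^{1/2}(\zeta\Lambda)^{1/2}\lesssim\Lambda .
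\]
We multiply the difference of the equations,
\[
Z_{ssss}=F^1-F^2+(\sigma^2Z_s)_s+(k\tau^1)_s,
\]
by $Z_t$ and integrate. The term with $\sigma^2$ is $O(\beta\zeta|Z_t|_2)$. For the last term, \eqref{constr} applied to both solutions gives
\[
\int_0^1(k\tau^1)_s\cdot Z_t=-\int_0^1(kZ_s)_s\cdot X^2_t=O(\Lambda\zeta\beta).
\]
Therefore
\[
\frac12\frac{\rm d}{{\rm d}t}|Z_{ss}|_2^2+2\pi|Z_t|_2^2\lesssim\beta\zeta\big(|Z_t|_2+\beta\zeta\big).
\]
Adding the inequality $\frac{\rm d}{{\rm d}t}|Z|_2^2\le2\zeta|Z_t|_2$ and using Young's inequality, we obtain
\[
\frac{\rm d}{{\rm d}t}\big(|Z|_2^2+|Z_{ss}|_2^2\big)\le C\beta^2\big(|Z|_2^2+|Z_{ss}|_2^2\big).
\]
As $\beta^2$ is integrable, $Z(0)=0$ implies $Z=0$.
\end{proof}

To finish, choose $d<\min_{[0,T]}D(X(t))$ in Section \ref{S3}. By Lemma \ref{uniq}, $X^*=X$ on $[0,T_*]$. If $T_\ep<T$ along a subsequence, then \eqref{alt} and \eqref{conv} would give $D(X(T_*))=d$, a contradiction. Hence $T_\ep=T$ for all small $\ep$.

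Estimate \eqref{c2} is now \eqref{apriori}. Since the limit does not depend on the subsequence, \eqref{c1} and \eqref{c3} hold for the whole family. This completes the proof of Theorem \ref{main}.

Sections \ref{S3} and \ref{S4} use the limit curve only through $X(0)$. For every $0<d<D(X(0))$, they produce a solution that exists until time $T$ or until $D$ drops to $d$. Letting $d\to0$ and using uniqueness gives the existence up to contact mentioned after the theorem.

\section{Appendix}

We show that (H1)--(H4) are met by weak solutions of the fluid--structure problem. The proof of Theorem \ref{main} does not depend on this section.

\subsection{A rigid fibre}

Take $b=g=c=0$. Consider a rigid body of constant positive density occupying the closure of a smooth subdomain of $\Omega$, with initial data of finite energy. By Feireisl \cite{Fe}, there is a global weak solution: $u_\ep$ is rigid on the body, the energy inequality holds, and the momentum balance holds for smooth solenoidal test functions that are rigid near the body.

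Suppose the body contains the balls $B(X_i,r_0\ep)$ and is a compact subset of $\mathcal B(t)$. The radial average of a rigid field equals its value at the centre, which gives (H2). Hypothesis (H3) follows by approximating the test function.

\subsection{An elastic chain}

\begin{Proposition}
Let $\varrho_\ep\equiv1$, let $u_\ep(0)\in L^2(\Omega)$ be solenoidal and tangent to $\partial\Omega$, and let $X_i(0)$ be given. In case {\rm(F)} there is a pair $(u_\ep,X_\ep)$ satisfying {\rm(H1)--(H4)} such that $u_\ep(t)$ is rigid on each ball $B(X_i(t),r_0\ep)$ for a.a.\ $t$. The momentum balance in {\rm(H3)} holds also for test functions that are rigid, rather than constant, on each $B(X_i,r\ep)$.
\end{Proposition}

\begin{proof}
We use a penalization as in \cite{BCM} and the compactness argument of \cite{SST}. Here $\ep$ is fixed. Let $P_i$ be the $L^2$ projection onto rigid fields on $B_i=B(X_i,r_0\ep)$. Define forces $F_i$ by $\sum F_i\cdot Y_i=\la(W[Y]-E'(X)[Y])$. For $k\ge0$, consider
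\begin{gather*}
\partial_tu+\Div(u\otimes u)+\nabla p=\Delta u+b+\sum_iF_i\,\eta_\ep(\cdot-X_i)-k\sum_i\mathbf 1_{B_i}(u-P_iu),\\
\Div u=0,\qquad u|_{\partial\Omega}=0,\qquad X_i'=(\eta_\ep*u)(X_i).
\end{gather*}
The added terms are continuous in $(u,X)\in L^2\times\R^{3N+3}$ and bounded on bounded sets. The Galerkin method therefore gives a global weak solution $(u^k,X^k)$. It satisfies (H4) with the additional dissipation $k\sum_i\|u^k-P_iu^k\|^2_{L^2(B_i)}$.

Along a subsequence, $X^k\to X$ uniformly and $u^k\rightharpoonup u$ in $L^2(0,T;W^{1,2}_0)$. The limit is rigid on the balls and satisfies (H1), (H2), and (H4). For large $k$, the penalty vanishes on any test function that is rigid on the balls $B(X_i,r\ep)$. It remains to prove that $u^k\to u$ strongly in $L^2((0,T')\times\Omega)$, with $T'$ as in (H3).

Fix $\theta>0$ and $t_0\in[0,T']$. Let $\mathcal V$ be the space of solenoidal $W^{1,2}_0$ fields that are rigid on each $B(X_i(t_0),(r_0+\theta)\ep)$, and let $\Pi$ be the $L^2$ projection onto its closure. For large $k$, these balls contain the $B_i^k(t)$ on an interval $I\ni t_0$ whose length depends only on $\theta$. Hence $\partial_tu^k$ is bounded in $L^{4/3}(I;\mathcal V')$, and $\Pi u^k$ is precompact in $L^2(I\times\Omega)$ by the Aubin--Lions lemma.

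Given $\alpha>0$, if $\theta$ is small enough, then for $t\in I$, large $k$, and all solenoidal $\psi\in W^{1,2}_0$,
\[
\|\psi-\Pi\psi\|_2\le\alpha\|\nabla\psi\|_2+\theta^{-1}\sum_i\|\psi-P_i\psi\|_{L^2(B_i^k(t))}.
\]
Otherwise, Rellich's theorem would produce a field $\psi$, rigid on separated balls, that cannot be approximated in $L^2$ by fields rigid near those balls. Such an approximation does exist: the potential \eqref{Poin} of $\psi-P_i\psi$ belongs to $W^{1,2}$ and vanishes on $B_i$, so it can be cut off in a thin shell.

For $\psi=u^k$, the last sum tends to zero in $L^2(0,T)$. Since $\alpha$ is arbitrary, strong convergence follows.
\end{proof}

The system with $k=0$ is a version of Peskin's immersed boundary model \cite{Pe}. It also satisfies (H1)--(H4), so Theorem \ref{main} identifies its limit as well.

\begin{thebibliography}{99}\small
\bibitem{AO} D. Albritton, L. Ohm. Rods in flows: the PDE theory of immersed elastic filaments. Preprint, 2025.
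\bibitem{ALLM} F. Alouges, A. Lefebvre-Lepot, J. Levillain, C. Moreau. The $N$-link model for slender rods in a viscous fluid: well-posedness and convergence to classical elastohydrodynamics equations. Preprint, 2025.
\bibitem{Bat} G. K. Batchelor. Slender-body theory for particles of arbitrary cross-section in Stokes flow. \emph{J. Fluid Mech.} 44, 1970.
\bibitem{BCM} C. Bost, G.-H. Cottet, E. Maitre. Convergence analysis of a penalization method for the three-dimensional motion of a rigid body in an incompressible viscous fluid. \emph{SIAM J. Numer. Anal.} 48, 2010.
\bibitem{BFRZ} M. Bravin, E. Feireisl, A. Roy, A. Zarnescu. On the impact of clusters of rigid balls on the motion of a viscous fluid. arXiv:2607.16470.
\bibitem{Cox} R. G. Cox. The motion of long slender bodies in a viscous fluid. Part 1. \emph{J. Fluid Mech.} 44, 1970.
\bibitem{DGR} L. Desvillettes, F. Golse, V. Ricci. The mean-field limit for solid particles in a Navier--Stokes flow. \emph{J. Stat. Phys.} 131, 2008.
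\bibitem{DE} M. Doi, S. F. Edwards. \emph{The Theory of Polymer Dynamics}. Oxford, 1986.
\bibitem{Fe} E. Feireisl. On the motion of rigid bodies in a viscous incompressible fluid. \emph{J. Evol. Equ.} 3, 2003.
\bibitem{FRZ} E. Feireisl, A. Roy, A. Zarnescu. On the motion of a nearly incompressible viscous fluid containing a small rigid body. arXiv preprint, June 2022.
\bibitem{Gon} O. Gonzalez. Theorems on the Stokesian hydrodynamics of a rigid filament in the limit of vanishing radius. \emph{SIAM J. Appl. Math.} 81, 2021.
\bibitem{GH} J. Gray, G. J. Hancock. The propulsion of sea-urchin spermatozoa. \emph{J. Exp. Biol.} 32, 1955.
\bibitem{HH} P. Hadr\'e, R. M. H\"ofer. Homogenization of the Stokes equations with slender bodies. arXiv:2610.31480.
\bibitem{HI} J. He, D. Iftimie. A small solid body with large density in a planar fluid is negligible. \emph{J. Dynam. Differential Equations} 31, 2019; On the small rigid body limit in 3D incompressible flows. \emph{J. Lond. Math. Soc.} 104, 2021.
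\bibitem{HPS} R. M. H\"ofer, C. Prange, F. Sueur. Motion of several slender rigid filaments in a Stokes flow. \emph{J. \'Ec. polytech. Math.} 9, 2022.
\bibitem{La} C. Lacave. 3D viscous incompressible fluid around one thin obstacle. arXiv:1112.4147.
\bibitem{LT} C. Lacave, T. Takahashi. Small moving rigid body into a viscous incompressible fluid. \emph{Arch. Ration. Mech. Anal.} 223, 2017.
\bibitem{MO} Y. Mori, L. Ohm. Well-posedness and applications of classical elastohydrodynamics for a swimming filament. \emph{Nonlinearity} 36, 2023.
\bibitem{MOS} Y. Mori, L. Ohm, D. Spirn. Theoretical justification and error analysis for slender body theory. \emph{Comm. Pure Appl. Math.} 73, 2020.
\bibitem{Ohm} L. Ohm. The slender body free boundary problem. Preprint, 2025.
\bibitem{Pe} C. S. Peskin. The immersed boundary method. \emph{Acta Numer.} 11, 2002.
\bibitem{SST} J. A. San Mart\'in, V. Starovoitov, M. Tucsnak. Global weak solutions for the two-dimensional motion of several rigid bodies in an incompressible viscous fluid. \emph{Arch. Ration. Mech. Anal.} 161, 2002.
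\bibitem{WG} C. H. Wiggins, R. E. Goldstein. Flexive and propulsive dynamics of elastica at low Reynolds number. \emph{Phys. Rev. Lett.} 80, 1998.
\end{thebibliography}

\end{document}
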